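# A Morrey estimate for Lipschitz metrics and local existence for the Einstein vacuum equations with one Killing field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the concentration of energy on small discs for waves in two space dimensions when the metric is only Lipschitz. We deduce that, for the Einstein vacuum equations with $U(1)$ symmetry over the torus, the time of existence is controlled by the $H^s$ norm of the data for every $s>4/3$. The data may be large and unpolarized. The scaling exponent is $1$, and the general theory of quasilinear wave equations requires $s>7/4$. Our range includes data containing any finite number of impulsive gravitational waves.

## 1. Introduction

We shall prove the estimate
$$
\Bigl\|\,\sup_{x,\,R>0}\ \frac1R\int_{B(x,R)}|u(t,y)|^2\,dy\,\Bigr\|_{L^2_t(I)}
\le C\,\lambda^{\frac23+\eta}\bigl(\|u\|_{L^\infty_tL^2_x}+\|F\|_{L^1_tL^2_x}\bigr)^2
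\tag{1.1}
$$
and apply it to the Einstein equations. Here $\lambda\ge1$, $0<\eta<1$, and $u:I\times\mathbb R^2\to\mathbb C^2$ has spatial frequencies in $\lambda/4\le|\xi|\le4\lambda$. The function $u$ solves
$$
\partial_tu=\Lambda\cdot\nabla u+F,\qquad \Lambda\cdot\nabla=\beta\cdot\nabla+c\,S\cdot E\nabla ,
\tag{1.2}
$$
where
$$
S\cdot v=v_1S_1+v_2S_2,\qquad S_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad S_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
The function $c(t,x)$ and the vector field $\beta(t,x)$ are real, and $E(t)$ is a positive symmetric matrix. This is the first order form of a wave equation whose time slices are written in isothermal coordinates.

We take the coefficients to be smooth. The constant $C$ depends only on $\eta$ and on a number $M$ for which
$$
M^{-1}\le c\le M,\qquad |\beta|+|E|+|E^{-1}|\le M,\qquad \int_Ib\,dt\le M,
\tag{1.3}
$$
where $b(t)=1+\|\nabla_x c\|_{L^\infty_x}+\|\nabla_x\beta\|_{L^\infty_x}+|E'|$. No time derivative of $c$ or $\beta$ is involved.

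Bilinear space-time estimates were brought into the local theory of nonlinear waves by Klainerman and Machedon [10]. They were extended to smooth metrics by Sogge [25], to metrics of bounded curvature by Smith and Sogge [22], and to metrics with two derivatives in $L^1_tL^\infty_x$ by Tataru [27]. Gavrus, Jao and Tataru [8] treated wave maps in two space dimensions on a prescribed metric of similar regularity. The metrics we meet below are produced by the waves themselves, and we control only one derivative in $L^1_tL^\infty_x$.

Taking $R=\lambda^{-1}$ in (1.1) gives, up to $\eta$, the $L^4_tL^\infty_x$ estimate of Tataru [26]. Its exponent is sharp for Lipschitz metrics [23]. We also need the larger radii, where (1.1) plays the part of the improved Strichartz estimate of Klainerman and Tataru [13].

Our application is to vacuum space-times with a spacelike Killing field,
$$
{}^{(4)}g=e^{-2\phi^1}g+e^{2\phi^1}(dx^3+\mathcal A)^2,\qquad d\mathcal A=e^{-4\phi^1}*_gd\phi^2 .
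$$
Here $g$ is a Lorentzian metric in $1+2$ dimensions and $\phi^2$ is the twist potential. The vacuum equations reduce [17], [5] to
$$
\operatorname{Ric}(g)=\phi^*G,\qquad \phi=(\phi^1,\phi^2)\ \text{ is a wave map from $g$ to $G$},
\tag{1.4}
$$
where $G=2(d\phi^1)^2+\frac12e^{-4\phi^1}(d\phi^2)^2$ is a hyperbolic metric.

We take the time slices to be $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. The four-dimensional space-time then has slices $\mathbb T^3$ when $d\mathcal A$ has zero flux. We use the constant mean curvature gauge
$$
g=-N^2dt^2+h_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad h=e^{2\gamma}\sigma(t),\qquad \int\beta\,dx=0 .
\tag{1.5}
$$
The matrix $\sigma(t)$ is independent of $x$ and has determinant one. The second fundamental form is $K=H+\frac t2h$, with $H$ traceless and $t<0$.

Let $n=N^{-1}(\partial_t-\beta\cdot\nabla)$ and $Y=e^{2\gamma}n\phi$. With lengths and $\Delta$ taken relative to $\sigma$ and $G$, the Einstein equations consist of the constraints
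$$
\sigma^{jk}\partial_kH_{ij}=-G(Y,\partial_i\phi),\qquad
2\Delta\gamma=\tfrac12t^2e^{2\gamma}-e^{-2\gamma}\bigl(|H|^2+|Y|^2\bigr)-|\nabla\phi|^2,
\tag{1.6}
$$
and the evolution equations
$$
\begin{aligned}
(\partial_t-\mathcal L_\beta)h&=-2NK,\\
(\partial_t-\mathcal L_\beta)K_{ij}&=-\nabla^h_i\nabla^h_jN+N\bigl(R^h_{ij}+tK_{ij}-2h^{kl}K_{ik}K_{jl}-G(\partial_i\phi,\partial_j\phi)\bigr).
\end{aligned}
\tag{1.7}
$$

By *$H^s$ data* at time $t$ we mean a solution $(\sigma,\gamma,H,\phi,Y)$ of (1.6) with $H\in L^2$ for which
$$
\mathcal N_s(t)=|t|+|t|^{-1}+|\sigma|+\|\gamma\|_{L^\infty}+\|\phi\|_{H^s}+\|Y\|_{H^{s-1}}
$$
is finite.

**Theorem 1.1.** *Let $\frac43<s<2$ and $M_0>0$. There are $T>0$ and $C$, depending only on $s$ and $M_0$, with the following property. All smooth data with $\mathcal N_s(t_0)\le M_0$ give rise to a smooth solution of (1.4), (1.5) for $|t-t_0|\le T$, and $\mathcal N_s(t)\le C$ on this interval.*

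In particular, if the foliation breaks down at a time $t_*\in(-\infty,0)$, then $\mathcal N_s(t)\to\infty$ as $t\to t_*$, for every $s>4/3$.

By an *$H^s$ solution* we mean a distributional solution of (1.6), (1.7) and the wave map equation, the last in divergence form, such that $\sigma$ is Lipschitz, $N$ has a positive lower bound, and
$$
(\phi,Y)\in C_t(H^s\times H^{s-1}),\qquad \gamma,N,\beta\in L^\infty_tW^{2,3/2},\qquad H\in L^\infty_tW^{1,3/2}.
$$

**Theorem 1.2.** *Let $\frac43<s<2$. All $H^s$ data give rise to an $H^s$ solution, on an interval whose length depends only on $s$ and on a bound for $\mathcal N_s(t_0)$. If $s>\frac32$, this solution is unique, and $(\phi,Y)$ depends continuously on the data in $C_t(H^{s'}\times H^{s'-1})$ for each $s'<s$.*

Without symmetry, the time of existence is controlled at $s=2$ by the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel [11]. For (1.4), the theorem of Smith and Tataru [24] applies in wave coordinates when $s>7/4$. To our knowledge this was the best result for general data. Elliptic gauges for (1.4) are studied at higher regularity in [6], [9] and [28]. Results at the level of the energy are known under a second symmetry [14], [2].

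For timelike minimal surfaces, the related idea that the metric is effectively quadratic in the waves is exploited in [1] and [18]. In two space dimensions, [1] reaches $3/8$ of a derivative above scaling.

Passing below $s=3/2$ admits impulsive waves. Let $\phi$ be continuous, nonconstant and piecewise smooth, and let $Y$ be piecewise smooth with $\int G(Y,\partial_i\phi)\,dx=0$. The first equation in (1.6) can then be solved for $H$. The second is solved by minimizing the convex functional
$$
\int|\nabla\gamma|^2+\tfrac14t^2e^{2\gamma}+\tfrac12e^{-2\gamma}(|H|^2+|Y|^2)-\gamma|\nabla\phi|^2\,dx .
$$
These are $H^s$ data for every $s<3/2$. Theorem 1.2 thus gives a solution whatever the number, strength and position of the fronts.

Two colliding impulsive waves were treated without symmetry by Luk and Rodnianski [15], and three small polarized waves over $\mathbb R^2$ by Luk and Van de Moortel [16]. Those papers also describe the propagation of the singularities, which we do not. We also leave open uniqueness for $s\le3/2$ and existence for $1<s\le4/3$.

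In Section 2 we reduce (1.1) to a bilinear estimate by decomposing in the angle between two waves, as in [22]. The use of short time intervals goes back to [3] and [26], and their length is tied to the angle as in [4]. The bilinear estimate is proved in Section 3 by an interaction functional, in the spirit of [7], [20] and the physical space arguments of [12], [29]. No parametrix is needed. Section 4 contains the proof of Theorem 1.1, for which we write the wave map in a Coulomb frame as in [19], [21]. Section 5 contains the proof of Theorem 1.2.

## 2. Angular Reductions

In this section implicit constants may depend on $M$ and $\eta$. We normalize
$$
\|u\|_{L^\infty L^2}+\|F\|_{L^1L^2}=1 .
$$

Let $\vartheta(t,\xi)$ be the polar angle of $E(t)\xi$, and set
$$
e(\vartheta)=(\cos\vartheta,\sin\vartheta),\qquad \Pi^\pm(\vartheta)=\tfrac12\bigl(\mathrm{Id}\pm S\cdot e(\vartheta)\bigr).
$$
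The projections $\Pi^\pm(\vartheta(t,D))$ commute with $S\cdot E\nabla$. For a function $\chi$ on the circle, put
$$
u_\chi=\chi(\vartheta(t,D))\,\Pi^+(\vartheta(t,D))\,u .
$$
By the triangle inequality it suffices to bound the left side of (1.1) for $u_\chi$, where $\chi$ is a fixed smooth function supported in an arc of length one, and for its analogue with $\Pi^-$. The only change for $\Pi^-$ is the sign of the main term in Section 3, so we discuss $\Pi^+$.

Let $\alpha_0$ be the dyadic number in $(\frac12\lambda^{-1/3},\lambda^{-1/3}]$. For dyadic $\alpha\in[\alpha_0,1]$ write $k=\lambda\alpha$. Cover the circle with bounded overlap by arcs $\kappa$ of length $\delta\alpha$. The constant $\delta\le\frac18$ depends only on $M$ and $\eta$, and is fixed in Section 3.

Call a family $(\chi_\kappa)$ *admissible* if $\chi_\kappa$ is supported in $\kappa$ and $|\chi_\kappa^{(j)}|\le(\delta\alpha)^{-j}$ for $0\le j\le20$. We write $u_\kappa=u_{\chi_\kappa}$. At each time, the frequencies of $u_\kappa$ lie in a rectangle with sides $O(\lambda)$ and $O(\delta k)$.

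**Lemma 2.1.** *Let $J\subset I$ be an interval with $\int_Jb\,dt\le\alpha$. Define $F_\kappa=(\partial_t-\Lambda\cdot\nabla)u_\kappa$ and*
$$
n_\kappa=\|u_\kappa\|_{L^\infty(J;L^2)}+\|F_\kappa\|_{L^1(J;L^2)} .
$$
*Then $\sum_\kappa n_\kappa^2\lesssim1$.*

*Proof.* After inserting a radial cutoff, we have $u_\kappa=m_\kappa(t,D)u$, where $m_\kappa$ is a bump function adapted to the rectangle above. Its kernel has first moment $O(k^{-1})$, and $|\partial_tm_\kappa|\lesssim b/\alpha$.

Let $\tilde\Lambda$ be obtained by smoothly truncating $c$ and $\beta$ to frequencies at most $k$. Then $\|\Lambda-\tilde\Lambda\|_{L^\infty_x}\lesssim b/k$, and
$$
F_\kappa=(\partial_tm_\kappa)u+m_\kappa\bigl(F+(\Lambda-\tilde\Lambda)\cdot\nabla u\bigr)-(\Lambda-\tilde\Lambda)\cdot\nabla u_\kappa+[m_\kappa,\tilde\Lambda\cdot\nabla]u .
$$
Since $m_\kappa$ commutes with $S\cdot E\nabla$, the last term equals
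$$
[m_\kappa,\tilde\beta]\cdot\nabla u+[m_\kappa,\tilde c]\,S\cdot E\nabla u .
$$
These two commutators have norm $O(b/k)$ on $L^2$. They involve only those frequencies of $u$ that lie within distance $k$ of the support of $m_\kappa$, and these sets overlap boundedly. Hence
$$
\Bigl(\sum_\kappa\|F_\kappa(t)\|_2^2\Bigr)^{1/2}\lesssim\|F(t)\|_2+\alpha^{-1}b(t).
$$
Minkowski's inequality gives $\sum_\kappa\|F_\kappa\|^2_{L^1(J;L^2)}\lesssim1$. Finally, for any fixed $t_J\in J$, the energy inequality gives
$$
n_\kappa\lesssim\|u_\kappa(t_J)\|_2+\|F_\kappa\|_{L^1(J;L^2)},
$$
and the lemma follows by orthogonality at time $t_J$. ∎

Fix a Schwartz function $w\ge0$ such that $w\ge1$ on the unit disc and $\widehat w$ is supported in the unit disc. Write $w_R(x)=w((x-x_0)/R)$.

**Lemma 2.2.** *For all $R>0$ we have $R^{-1}\int w_R|u_\kappa|^2dx\lesssim k\|u_\kappa\|_2^2$. If $R\lesssim k^{-1}$, then*
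$$
R^{-1}\int w_R|u_\kappa|^2\,dx\lesssim k\int\frac{|u_\kappa(y)|^2}{1+k|y-x_0|}\,dy .
$$

*Proof.* Use coordinates $(z_1,z_2)$ with $z_1$ along the long side of the frequency rectangle. The reproducing formula and the Schwarz inequality give
$$
|u_\kappa|^2\lesssim L*|u_\kappa|^2,\qquad L(z)=\lambda k\,(1+\lambda|z_1|+k|z_2|)^{-10}.
$$
In $\int w_R(x)L(x-y)\,dx$, bound $w_R$ by its supremum over $x_1$ and integrate first in $x_1$. The result is $O(Rk)$, which proves the first claim.

If $R\lesssim k^{-1}$, then
$$
1+k|y-x_0|\lesssim(1+k|x-y|)(1+|x-x_0|/R).
$$
The decay of $L$ and $w$ absorbs these two factors, and the same computation proves the second claim. ∎

We now decompose in the angle. Let $\zeta_0\in C_0^\infty(-2,2)$ equal one on $[-1,1]$, and let $\zeta(s)=\zeta_0(s)-\zeta_0(2s)$. Write $\int w_R|u_\chi|^2dx$ as a double integral over frequencies $\xi,\xi'$ with angles $\vartheta,\vartheta'$, and insert
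$$
1=\zeta_0\Bigl(\frac{\vartheta-\vartheta'}{\alpha_0}\Bigr)+\sum_{\alpha_0<\alpha\le1}\zeta\Bigl(\frac{\vartheta-\vartheta'}{\alpha}\Bigr).
$$
In the term with index $\alpha$, insert partitions of unity in $\vartheta$ and $\vartheta'$ subordinate to the arcs $\kappa$. Write $\kappa\sim\kappa'$ for the pairs that contribute. Each $\kappa$ occurs in boundedly many pairs. When $\alpha>\alpha_0$, the two arcs of a pair are at distance at least $\alpha/4$.

For each pair, separate the variables by writing $\zeta$, or $\zeta_0$, as the integral of its Fourier transform. This multiplies the cutoffs by $e^{i\tau\vartheta/\alpha}$. The resulting families are admissible up to a factor $C(1+|\tau|)^{20}$, which is absorbed by the rapid decay in $\tau$.

It therefore suffices to estimate, for admissible families,
$$
Z_\alpha(t)=\sup_{x_0,R}\ \sum_{\kappa\sim\kappa'}R^{-1}\Bigl|\int w_R\,\langle u_\kappa,u_{\kappa'}\rangle\,dx\Bigr| .
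$$
The first part of Lemma 2.2 gives $Z_{\alpha_0}\lesssim\lambda\alpha_0\le\lambda^{2/3}$.

Suppose that $\alpha>\alpha_0$. The frequency supports of $u_\kappa$ and $u_{\kappa'}$ are then at distance $\gtrsim k$, so the integral vanishes unless $R\lesssim k^{-1}$. Define
$$
W(z)=\bigl((\delta k)^{-2}+|z|^2\bigr)^{\frac{\eta-1}2},\qquad
\mathcal I_{\kappa\kappa'}(t)=\iint W(x-y)\,|u_\kappa(x)|^2|u_{\kappa'}(y)|^2\,dx\,dy .
$$
We have
$$
(1+k|x-x_0|)^{-1}(1+k|y-x_0|)^{-1}\le(1+k|x-y|)^{-1}\lesssim k^{\eta-1}W(x-y).
$$
The second part of Lemma 2.2 thus yields
$$
Z_\alpha(t)\lesssim\sum_{\kappa\sim\kappa'}\bigl(k^{1+\eta}\,\mathcal I_{\kappa\kappa'}(t)\bigr)^{1/2}.
$$

We show in the next section that, for $J$ as in Lemma 2.1,
$$
\int_J\mathcal I_{\kappa\kappa'}\,dt\lesssim\alpha^{-1}n_\kappa^2\,n_{\kappa'}^2 .
\tag{2.1}
$$
Granting this, Lemma 2.1 gives $\|Z_\alpha\|_{L^2(J)}\lesssim\lambda^{(1+\eta)/2}$. Since $I$ is a union of $O(\alpha^{-1})$ such intervals,
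$$
\|Z_\alpha\|_{L^2(I)}\lesssim\lambda^{(1+\eta)/2}\alpha^{-1/2}.
$$
Summing over $\alpha>\alpha_0$ proves (1.1).

## 3. Bilinear Estimates

The two waves in (2.1) have relative velocity of size $\alpha$. We use a bounded weight which increases in the direction of that velocity. Its gradient is $O(|x-y|^{-1})$, which is why one derivative of the coefficients suffices.

**Theorem 3.1.** *If $\delta$ is sufficiently small, depending on $M$ and $\eta$, then (2.1) holds for all $\alpha>\alpha_0$ and all $\kappa\sim\kappa'$.*

*Proof.* In this proof the constants are independent of $\delta$. Write $v=u_\kappa$ and $v'=u_{\kappa'}$. Let $\vartheta_\kappa$ be the center of $\kappa$, and let $e_\kappa=e(\vartheta_\kappa)$. Then $|e_\kappa-e_{\kappa'}|\gtrsim\alpha$.

The equation for $v$ gives
$$
\partial_t|v|^2=\operatorname{div}\bigl(\beta|v|^2+cE\,\mathbf s(v)\bigr)+O\bigl(b|v|^2+|F_\kappa||v|\bigr),\qquad \mathbf s(v)_a=\langle S_av,v\rangle .
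\tag{3.1}
$$
If $z\in\mathbb C^2$ satisfies $\Pi^+(\vartheta_\kappa)z=z$, then $\mathbf s(z)=e_\kappa|z|^2$, because $S\cdot e_\kappa^\perp$ anticommutes with $S\cdot e_\kappa$. Consequently
$$
\bigl|\mathbf s(v)-e_\kappa|v|^2\bigr|\le C|v|\,|\Pi^-(\vartheta_\kappa)v| .
$$
Moreover
$$
\Pi^-(\vartheta_\kappa)v=\bigl(\Pi^+(\vartheta(t,D))-\Pi^+(\vartheta_\kappa)\bigr)v .
$$
After a cutoff to the doubled sector, this multiplier is $\delta\alpha$ times a bump function adapted to a $\lambda\times\delta k$ rectangle. Its kernel $L_\kappa$ therefore satisfies
$$
\int|L_\kappa(z)|(1+\delta k|z|)\,dz\le C\delta\alpha .
$$
Since $W(z+z')\le(1+\delta k|z'|)W(z)$, the Schwarz inequality gives
$$
\int W(x-y)\,\bigl|\mathbf s(v)-e_\kappa|v|^2\bigr|(x)\,dx\le C\delta\alpha\int W(x-y)|v(x)|^2\,dx .
\tag{3.2}
$$
The same holds for $v'$, with $e_{\kappa'}$ in place of $e_\kappa$.

Let $\mathbf e$ be the unit vector in the direction of $e_\kappa-e_{\kappa'}$, and set
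$$
\Theta(z)=(z\cdot\mathbf e)\,W(z)\,(1+|z|^2)^{-\eta/2}.
$$
Then
$$
|\Theta|+|z||\nabla\Theta|\le C,\qquad|\nabla\Theta|\le CW,\qquad \mathbf e\cdot\nabla\Theta\ge\eta W-C .
\tag{3.3}
$$
The first two bounds are immediate from $W\le|z|^{\eta-1}$ and $|z||\nabla W|\le W$. For the third, note that
$$
\mathbf e\cdot\nabla\bigl((z\cdot \mathbf e)W\bigr)=W\Bigl(1-\frac{(1-\eta)(z\cdot\mathbf e)^2}{(\delta k)^{-2}+|z|^2}\Bigr)\ge\eta W .
$$
The last factor in $\Theta$ changes this by $O(W\min(1,|z|^2))$, which is bounded.

Now define
$$
Q(t)=\iint\Theta\bigl(E^{-1}(x-y)\bigr)\,|v(x)|^2|v'(y)|^2\,dx\,dy ,
$$
so that $|Q|\le Cn_\kappa^2n_{\kappa'}^2$ on $J$. Differentiate using (3.1), and integrate by parts. In the resulting integral, replace $\beta(y)$ and $c(y)$ by $\beta(x)$ and $c(x)$.

By the first bound in (3.3), this replacement costs at most $Cb\|v\|_2^2\|v'\|_2^2$. The term in which $\partial_t$ falls on $E^{-1}$ satisfies the same bound. The terms containing $\beta$ now cancel, and we obtain
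$$
-Q'=\iint c(x)\,(\nabla\Theta)\bigl(E^{-1}(x-y)\bigr)\cdot\Bigl(\mathbf s(v(x))|v'(y)|^2-|v(x)|^2\,\mathbf s(v'(y))\Bigr)dx\,dy+O(\mathcal R),
$$
where
$$
\mathcal R=b\|v\|_2^2\|v'\|_2^2+\|F_\kappa\|_2\|v\|_2\|v'\|_2^2+\|F_{\kappa'}\|_2\|v'\|_2\|v\|_2^2 .
$$
Since $W(E^{-1}z)\approx W(z)$, the bounds (3.2) and (3.3) imply
$$
-Q'\ge(C^{-1}-C\delta)\,\alpha\,\mathcal I_{\kappa\kappa'}-C\mathcal R .
$$
Choose $\delta\le(2C^2)^{-1}$ and integrate over $J$. As $\int_J\mathcal R\,dt\le Cn_\kappa^2n_{\kappa'}^2$, this proves (2.1). ∎

## 4. Estimates for the Einstein Equations with $U(1)$ Symmetry

We use the classical fact that smooth data have a smooth local solution in the gauge (1.5); see [17], [5]. Indeed, Choquet-Bruhat's theorem gives a smooth development. The linearized mean curvature operator $-\Delta_h+|K|_h^2+|n\phi|^2$ is invertible, because $|K|_h^2\ge t^2/2$. The implicit function theorem thus gives the foliation, and the maximum principle gives $N>0$. Uniformization puts $h$ in the form (1.5), and a time-dependent translation normalizes $\beta$. Our task is to prove a priori estimates for such a solution.

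We first rewrite the wave map equation. Set
$$
\mathring\psi=\sqrt2\,d\phi^1+\tfrac{i}{\sqrt2}\,e^{-2\phi^1}d\phi^2,\qquad \mathring A=-\sqrt2\operatorname{Im}\mathring\psi,
$$
and
$$
\psi=e^{-i\theta}\mathring\psi,\qquad A=\mathring A+d\theta .
$$
The real function $\theta$ is determined by requiring
$$
\partial_1A_1+\partial_2A_2=0,\qquad\int A_t\,dx=0,\qquad\int\theta(t_0)\,dx=0 .
$$
With $D=\nabla^g+iA$, we then have
$$
D_\mu\psi_\nu=D_\nu\psi_\mu,\qquad D^\mu\psi_\mu=0,\qquad \partial_\mu A_\nu-\partial_\nu A_\mu=2\operatorname{Im}(\bar\psi_\mu\psi_\nu).
\tag{4.1}
$$
The middle equation is the wave map equation, and the other two are identities. Writing $a_i=\int A_i\,dx$, we deduce
$$
\begin{gathered}
\partial_1A_2-\partial_2A_1=2\operatorname{Im}(\bar\psi_1\psi_2),\qquad
-(\partial_1^2+\partial_2^2)A_t=2\sum_i\partial_i\operatorname{Im}(\bar\psi_t\psi_i),\\
a_i'=2\int\operatorname{Im}(\bar\psi_t\psi_i)\,dx .
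\end{gathered}
\tag{4.2}
$$

Let $\pi=e^\gamma\psi(n)$, $c=Ne^{-\gamma}$ and $E=\sigma^{-1/2}$, so that $\psi_t=c\pi+\beta^j\psi_j$. Write $\psi_x=(\psi_1,\psi_2)$. The constraints, the trace of the second equation in (1.7), and the traceless part of the first give
$$
\begin{aligned}
\sigma^{jk}\partial_kH_{ij}&=-e^\gamma\operatorname{Re}(\bar\pi\psi_i),\\
2\Delta\gamma&=\tfrac12t^2e^{2\gamma}-e^{-2\gamma}|H|^2-|\pi|^2-|\psi_x|^2,\\
-\Delta N+UN&=e^{2\gamma},\qquad U=\tfrac12t^2e^{2\gamma}+e^{-2\gamma}|H|^2+|\pi|^2,\\
\mathcal L_\beta\sigma-(\operatorname{div}\beta)\sigma&=2Ne^{-2\gamma}H+\sigma' .
\end{aligned}
\tag{4.3}
$$
The operators acting on $H$ and $\beta$ are elliptic with constant coefficients, and their kernels consist of the constants. The mean of the last equation and the trace of the first equation in (1.7) give
$$
\sigma'=-2\int Ne^{-2\gamma}H\,dx,\qquad 2(\partial_t-\beta\cdot\nabla)\gamma=\operatorname{div}\beta-tN .
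\tag{4.4}
$$

In coordinates, with $D_\mu$ now standing for $\partial_\mu+iA_\mu$, the first two equations in (4.1) read
$$
\begin{gathered}
D_t\psi_i=D_i(c\pi+\beta^j\psi_j),\qquad D_1\psi_2=D_2\psi_1,\\
D_t(e^\gamma\pi)=D_j\bigl(\beta^je^\gamma\pi+N\sigma^{jk}\psi_k\bigr).
\end{gathered}
$$
Consider the matrix
$$
\Psi=\pi\,\mathrm{Id}+S\cdot E\psi_x .
$$
The matrices $S_1,S_2$ anticommute and square to the identity. Together with $D_1\psi_2=D_2\psi_1$, this gives
$$
(S\cdot ED)\Psi=S\cdot ED\pi+(\sigma^{jk}D_j\psi_k)\,\mathrm{Id}.
$$
Using (4.4) to eliminate $\partial_t\gamma$, we find
$$
\partial_t\Psi=\Lambda\cdot\nabla\Psi+V\Psi ,
\tag{4.5}
$$
with $\Lambda$ as in (1.2) and $V$ a linear map on matrices.

We need only the following description of the coefficients. Let $f$ denote any smooth function of $(t,\sigma,\sigma',\gamma,N,\beta)$, and let $\mathbf w$ denote any component of $\nabla\gamma$, $\nabla N$, $\nabla\beta$, $H$ or $A$. Then the entries of $V$ and $\nabla\Lambda$ are finite sums of terms $f$ and $f\mathbf w$.

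Let $r=s-1\in(\frac13,1)$ and $\varepsilon=\frac14(r-\frac13)$. Define
$$
\|v\|_*=\sup_{x,\ 0<R\le1}R^{-\frac12-\varepsilon}\|v\|_{L^2(B(x,R))},\qquad m(t)=\|\Psi(t)\|_* ,
$$
and
$$
\mathcal M(t)=|t|+|t|^{-1}+|\sigma|+|a|+\|\gamma\|_\infty+\|\Psi\|_{H^r}.
$$
We write $v_\lambda=P_\lambda v$, for dyadic $\lambda\ge1$, for the Littlewood–Paley pieces of $v$, and use the norms $\|v\|_{H^\rho}^2=\sum\lambda^{2\rho}\|v_\lambda\|_2^2$. We shall often use that functions in $W^{1,3}(\mathbb T^2)$ are multipliers on $H^\rho$ for $|\rho|\le1$.

**Lemma 4.1.** *For $\rho>0$,*
$$
\|vv'\|_{H^{\rho-1/2}}\lesssim\|v\|_*\|v'\|_{H^\rho}+\|v'\|_*\|v\|_{H^\rho}.
$$
*In addition, $\|v_{\le\lambda}\|_\infty\lesssim\lambda^{1/2}\|v\|_*$.*

*Proof.* If $L$ is the kernel of $P_\lambda$ or $P_{\le\lambda}$, then $|L|*|v|^2\lesssim\lambda\|v\|_*^2$. The Schwarz inequality gives the second claim, and also
$$
\|P_\lambda(vv')\|_2\lesssim\lambda^{1/2}\|v\|_*\|v'\|_2 .
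$$
This handles $\lambda=1$. For $\lambda\ge2$, apply it to both terms of
$$
P_\lambda(vv')=P_\lambda(v\,v'_{>\lambda/8})+P_\lambda(v'_{\le\lambda/8}\,v_{>\lambda/8}),
$$
noting that $\|v'_{\le\lambda/8}\|_*\lesssim\|v'\|_*$. The resulting bounds are square summable with the required weight, since $\rho>0$. ∎

**Lemma 4.2.** *The following hold at each time, with constants depending only on $r$ and on a bound for $\mathcal M(t)$.*

*(i) We have $N\approx1$ and*
$$
\|(\gamma,N,\beta)\|_{W^{2,3/2}}+\|(H,A)\|_{W^{1,3/2}}+|\sigma'|+|a'|\lesssim1 .
$$
*Here $\Psi$ enters only through its $L^3$ norm.*

*(ii) $\|V\|_\infty+\|\nabla\Lambda\|_\infty\lesssim1+m^2$.*

*(iii) For $r\le\rho\le\frac32$,*
$$
\|V\|_{H^{\rho+1/2}}+\|\nabla\Lambda\|_{H^{\rho+1/2}}\lesssim(1+m)(1+\|\Psi\|_{H^\rho}).
$$

*Proof.* (i) Since $H^r\subset L^3$, expressions quadratic in $\Psi$ are bounded in $L^{3/2}$. Integrating the second equation of (4.3) bounds $\|H\|_2$, and hence the mean of $H$. The first equation then bounds $H$ in $W^{1,3/2}\subset L^6$. The second bounds $\gamma$ in $W^{2,3/2}$. We also have $\|U\|_{3/2}\lesssim1$.

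The maximum principle gives $N\le2/t^2$, so $N$ is bounded in $W^{2,3/2}$. For the lower bound, let $U_0=\int U\,dx$, and let $\omega$ be the solution of $\Delta\omega=U-U_0$ with mean zero. Then $\|\omega\|_\infty\lesssim1$, and $v=e^{-\omega}N$ satisfies
$$
-\Delta v-2\nabla\omega\cdot\nabla v+(U_0-|\nabla\omega|^2)v=e^{2\gamma-\omega}.
$$
At a minimum of $v$ this gives $U_0v\ge e^{2\gamma-\omega}$, so $N\gtrsim1$. The bounds for $\sigma'$, $\beta$, $A$ and $a'$ now follow from (4.4), (4.3) and (4.2).

Two consequences of (i) are used below. Each $f$ is bounded in $W^{1,6}\subset C^{2/3}$. Each $\mathbf w$ is bounded in $L^6$, so $\|\mathbf w\|_*\lesssim1$, because $\varepsilon<\frac16$.

(ii) Suppose that $\int_{B(x,R)}|v|\le R^{1+2\varepsilon}$ for all $x$ and all $R\le1$. Then $\|v_\lambda\|_\infty\lesssim\lambda^{1-2\varepsilon}$, so Fourier multipliers of order $-1$ send $v$ into $C^{2\varepsilon}$. Applying this to (4.2) and the first three equations of (4.3), we get
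$$
\|(H,\nabla\gamma,\nabla N,A)\|_{C^{2\varepsilon}}\lesssim1+m^2 .
$$
Since $Ne^{-2\gamma}$ is bounded in $C^{2/3}$, the last equation of (4.3) gives the same bound for $\nabla\beta$.

(iii) Let $Z=(1+m)(1+\|\Psi\|_{H^\rho})$. By Lemma 4.1, expressions quadratic in $\Psi$ are $O(Z)$ in $H^{\rho-1/2}$. Multiplication by $f$ is bounded on that space, since $|\rho-\frac12|\le1$. Hence $H$ and $A$ are $O(Z)$ in $H^{\rho+1/2}$.

As $\|H\|_*\lesssim1$, Lemma 4.1 also shows that $|H|^2$ is $O(Z)$ in $H^{\rho-1/2}$. Thus $\gamma$ and $N$ are $O(Z)$ in $H^{\rho+3/2}$.

Next, $\nabla(f\mathbf w)$ is a sum of terms of the form $f\nabla\mathbf w$ and $f\mathbf w\mathbf w'$. By Lemma 4.1 and the bound $\|\mathbf w\|_*\lesssim1$, it is $O(Z)$ in $H^{\rho-1/2}$ as soon as all the factors $\mathbf w,\mathbf w'$ that occur are $O(Z)$ in $H^{\rho+1/2}$.

Apply this first to $Ne^{-2\gamma}H$, which shows that $\nabla\beta$ is $O(Z)$ in $H^{\rho+1/2}$. Then apply it to the entries of $V$ and $\nabla\Lambda$. ∎

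**Lemma 4.3.** *Let $F_\lambda=(\partial_t-\Lambda\cdot\nabla)\Psi_\lambda$. For $r\le\rho\le\frac32$, with constants as in Lemma 4.2,*
$$
\Bigl(\sum_\lambda\lambda^{2\rho}\|F_\lambda\|_2^2\Bigr)^{1/2}\lesssim(1+m^2)(1+\|\Psi\|_{H^\rho}).
$$

*Proof.* We have $F_\lambda=[P_\lambda,\Lambda]\cdot\nabla\Psi+P_\lambda(V\Psi)$. Put $B=\|V\|_\infty+\|\nabla\Lambda\|_\infty$, and split the coefficients at frequency $\lambda/8$. The terms
$$
[P_\lambda,\Lambda_{\le\lambda/8}]\cdot\nabla\Psi,\qquad P_\lambda(V_{\le\lambda/8}\Psi),\qquad \Lambda_{>\lambda/8}\cdot\nabla\Psi_\lambda
$$
are bounded in $L^2$ by $CB\sum_{\mu\approx\lambda}\|\Psi_\mu\|_2$.

There remains
$$
P_\lambda(\Lambda_{>\lambda/8}\cdot\nabla\Psi+V_{>\lambda/8}\Psi).
$$
For the part $\Psi_{\le8\lambda}$, use the $L^\infty$ bound of Lemma 4.1. For a piece $\Psi_\mu$ with $\mu>8\lambda$, only frequencies $\gtrsim\mu$ of $\Lambda$ contribute, so this piece contributes at most $CB\|\Psi_\mu\|_2$. Altogether,
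$$
\|F_\lambda\|_2\lesssim B\sum_{\mu\gtrsim\lambda}\|\Psi_\mu\|_2+m\lambda^{1/2}\bigl(\|V_{>\lambda/8}\|_2+\|\nabla\Lambda_{>\lambda/8}\|_2\bigr).
$$
Sum in $\lambda$ and apply parts (ii) and (iii) of Lemma 4.2. ∎

*Proof of Theorem 1.1.* We consider $t\ge t_0$; the other direction is the same.

At time $t_0$, the form $\mathring\psi_x$ is bounded in $H^r$, the function $\theta$ in $H^s$, and $\Psi$ in $L^3$. Lemma 4.2(i) bounds $\gamma$ in $W^{1,6}$. Thus $e^{-i\theta}$, $e^{-2\phi^1}$ and $e^{-\gamma}$ are bounded multipliers on $H^r$, and $\mathcal M(t_0)\le M_1$ for some $M_1=M_1(s,M_0)$. From now on, constants depend only on $s$ and $M_0$.

Suppose that the solution is smooth on $I=[t_0,t_1]$ and that
$$
\sup_I\mathcal M\le M_1+1,\qquad\int_I(1+m^2)\,dt\le\epsilon_0 ,
\tag{4.6}
$$
where $\epsilon_0\le1$ is to be chosen. The energy inequality for each $\Psi_\lambda$, Lemma 4.3 and Minkowski's inequality give
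$$
\Bigl(\sum_\lambda\lambda^{2\rho}\sup_{[t_0,t]}\|\Psi_\lambda\|_2^2\Bigr)^{1/2}\le\|\Psi(t_0)\|_{H^\rho}+C\int_{t_0}^t(1+m^2)(1+\|\Psi\|_{H^\rho})\,dt'
\tag{4.7}
$$
for $r\le\rho\le\frac32$.

Take $\rho=r$, and use (4.4) and Lemma 4.2 for $\gamma$, $\sigma$ and $a$. We find that $\mathcal M\le M_1+C\epsilon_0$ on $I$. Fix $\epsilon_0$ so that $C\epsilon_0\le\frac12$. This improves the first bound in (4.6).

We improve the second bound by means of (1.1). By Lemma 4.2 and (4.6), the coefficients of (4.5), regarded as periodic functions on $\mathbb R^2$, satisfy (1.3). Moreover
$$
\|\Psi_\lambda\|_{L^\infty L^2}+\|F_\lambda\|_{L^1L^2}\lesssim\lambda^{-r}.
$$
Let $\varphi$ be a Schwartz function with $\varphi\ge1$ on $[-2,2]^2$ and with Fourier transform supported in the unit disc. For $\lambda\ge4$, each column of $\varphi\Psi_\lambda$ satisfies (1.2) on $\mathbb R^2$. The forcing term is the corresponding column of $\varphi F_\lambda-(\Lambda\cdot\nabla\varphi)\Psi_\lambda$. Let
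$$
X_\lambda(t)=\sup_{x,\ R\le1}R^{-1}\int_{B(x,R)}|\Psi_\lambda|^2\,dy .
$$
Then (1.1), with $\eta=\varepsilon$, gives
$$
\|X_\lambda\|_{L^2(I)}\lesssim\lambda^{\frac23+\varepsilon-2r}.
$$
For $\lambda<4$ this follows from Bernstein's inequality.

We have $\|\Psi_\lambda\|_*\lesssim\lambda^\varepsilon X_\lambda^{1/2}$. For radii $R\ge\lambda^{-1}$ this is immediate. For smaller radii it follows from $\|\Psi_\lambda\|_\infty^2\lesssim\lambda X_\lambda$. Since $r=\frac13+4\varepsilon$, we conclude that
$$
\|m\|_{L^4(I)}\lesssim\sum_\lambda\lambda^{\frac13+\frac32\varepsilon-r}\lesssim1 .
$$
Therefore
$$
\int_I(1+m^2)\,dt\le|I|+C|I|^{1/2}\le\tfrac12\epsilon_0 ,
$$
provided $|I|\le T$ for a suitable $T=T(s,M_0)$. By continuity, (4.6) holds for as long as the smooth solution exists in $[t_0,t_0+T]$.

To recover $\phi$, use
$$
d\theta=A+\sqrt2\operatorname{Im}(e^{i\theta}\psi),\qquad \mathring\psi=e^{i\theta}\psi .
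\tag{4.8}
$$
The first identity bounds $e^{i\theta}$ in $W^{1,3}$, so the second bounds $\mathring\psi$ in $H^r$. This bounds $d\phi^1$ in $H^r$, including its time component, and hence $\phi^1$ in $H^s$. Multiplying by $e^{2\phi^1}$ and $e^\gamma$ then bounds $\phi^2$ in $H^s$ and $Y$ in $H^r$. Thus $\mathcal N_s(t)\le C$.

It remains to show that smoothness cannot be lost at a time $t_*\le t_0+T$. By (4.7) and Gronwall's inequality, $\Psi$ is bounded in $H^{3/2}$ on $[t_0,t_*)$.

Suppose that $\Psi$ is bounded in $H^\rho$ for some $\rho\ge\frac32$. This space is an algebra, so elliptic regularity in (4.2) and (4.3) bounds $V$ and $\nabla\Lambda$ in $H^{\rho+1}$. The linear energy estimate for (4.5) then bounds $\Psi$ in $H^{\rho+1}$. By induction and (4.8), all Sobolev norms of the solution stay bounded.

The evolution equations now show that $(\sigma,\gamma,H,\phi,Y)$ converges in $C^\infty$ as $t\to t_*$. The limit is a smooth data set, from which we solve again. The two solutions join smoothly, because the equations determine all time derivatives at $t_*$ from the data. ∎

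## 5. Rough Solutions

*Proof of Theorem 1.2.* We first approximate the data by smooth data. The constraints imply that $H\in W^{1,3/2}$, that $\gamma\in W^{2,3/2}$, and that the total momentum $\int G(Y,\partial_i\phi)\,dx$ vanishes.

Let $\phi_n$ and $\tilde Y_n$ be mollifications of $\phi$ and $Y$, and let
$$
\mathcal K=\{v\in\mathbb R^2:\ v\cdot\nabla\phi=0\}.
$$
The total momentum of $(\phi_n,\tilde Y_n)$ tends to zero. It vanishes in the directions of $\mathcal K$, since $v\cdot\nabla\phi_n=0$ for $v\in\mathcal K$. On $\mathcal K^\perp$, the quadratic forms $\int|v\cdot\nabla\phi_n|^2dx$ converge to a positive definite form. There are therefore $v_n\in\mathcal K^\perp$, with $v_n\to0$, such that
$$
Y_n=\tilde Y_n+v_n\cdot\nabla\phi_n
$$
has zero total momentum.

Solve the first constraint for $H_n$, with the same mean as $H$. Then $H_n\to H$ in $W^{1,3/2}$. The linearization in $\gamma$ of the second constraint is
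$$
2\Delta-t_0^2e^{2\gamma}-2e^{-2\gamma}(|H|^2+|Y|^2).
$$
As a map from $W^{2,3/2}$ to $L^{3/2}$, it is Fredholm of index zero and injective. The implicit function theorem thus gives solutions $\gamma_n\to\gamma$ in $W^{2,3/2}$, and these are smooth by elliptic regularity.

By Theorem 1.1, the corresponding smooth solutions exist on a common interval, where they satisfy the bounds of Section 4 uniformly. The equations bound the time derivatives of $\phi_n,Y_n,\gamma_n,H_n$ in $H^{-2}$. By the Arzelà–Ascoli theorem, along a subsequence and uniformly in $t$:

- $\sigma_n$ converges;
- $(\phi_n,Y_n)$ converges in $H^{s'}\times H^{s'-1}$ for all $s'<s$;
- $\gamma_n$ converges in $W^{1,3}$, and $H_n$ converges in $L^3$.

Taking $s'>\frac43$, we see that $U_n$ converges in $L^{3/2}$. The last two equations of (4.3) then show that $N_n$ and $\beta_n$ converge in $H^1\cap C^0$.

In (1.6) and (1.7), second derivatives of $\gamma,N$ and first derivatives of $H$ occur linearly, with coefficients that converge uniformly. The remaining nonlinear terms, including those of the wave map equation, are products of a uniformly convergent factor with at most two factors that converge in $L^2$. Hence the limit solves the equations.

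To prove continuity in $H^s$, note that $\theta_n$ is bounded in $H^s$ and $\partial_t\theta_n$ in $L^2$. We may thus assume that $\theta_n$ and $\Psi_n$ converge as well. By (4.7) and Fatou's lemma,
$$
\sum_\lambda\lambda^{2r}\|\Psi_\lambda\|^2_{L^\infty L^2}<\infty ,
$$
so $\Psi\in C_tH^r$. The functions $e^{i\theta}$, $e^\gamma$ and $e^{2\phi^1}$ belong to $C_tW^{1,3}$. It follows from (4.8) that $(\phi,Y)\in C_t(H^s\times H^{s-1})$. This proves existence.

For uniqueness, we may lower $s$ so that $r=\frac12+2\nu$ with $0<\nu<\frac18$. We use the product rule on $\mathbb T^2$,
$$
H^{p}\cdot H^{q}\subset H^{l}\qquad\text{if}\quad p+q>0,\quad l\le\min(p,q),\quad l<p+q-1 .
\tag{5.1}
$$
At this regularity the derivation of (4.1)–(4.5) is valid in the sense of distributions. Expressions quadratic in $\Psi$ are bounded in $H^\nu$. Hence $\gamma,N,\beta$ are bounded in $H^{2+\nu}$, and $H,A,V$ are bounded in $H^{1+\nu}$. In particular, $\Lambda$ is Lipschitz in $x$.

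Let $H_0=\int H\,dx$. Integrate (1.7) over the torus, and integrate by parts in the terms containing $\nabla H$ and $\Delta\gamma$. This shows that $H_0'$ is the integral of a polynomial of degree at most two in $\mathbf w$ and $\Psi$, with coefficients of type $f$.

Now consider two solutions, and let $\delta$ denote the difference of corresponding quantities. Set
$$
d(t)=\|\delta\Psi\|_{H^{-1/2}}+\|\delta\gamma\|_2+|\delta\sigma|+|\delta H_0|+|\delta a| .
$$
We claim that
$$
\|\delta(\gamma,N,\beta)\|_{H^{1+\nu}}+\|\delta(H,A)\|_{H^\nu}+|\delta\sigma'|+|\delta H_0'|+|\delta a'|\lesssim d .
\tag{5.2}
$$
By (5.1),
$$
\|\Psi\,\delta\Psi\|_{H^{\nu-1}}\lesssim d,\qquad \|v\,\delta\gamma\|_{H^{\nu-1}}\lesssim\|v\|_2\|\delta\gamma\|_{H^{1/2}} .
$$
The first two equations of (4.3) therefore give
$$
\|\delta H\|_{H^\nu}+\|\delta\gamma\|_{H^{1+\nu}}\lesssim d+\|\delta\gamma\|_{H^{1/2}} .
$$
The last term is absorbed by interpolating between $L^2$ and $H^{1+\nu}$.

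Next, $(-\Delta+U)\delta N$ is $O(d)$ in $H^{\nu-1}$. Since $U\gtrsim1$, this gives $\|\delta N\|_{H^1}\lesssim d$. Since $U\in L^2$, it then gives $\|\delta N\|_{H^{1+\nu}}\lesssim d$. The remaining bounds in (5.2) follow directly from (4.4), the last equation of (4.3), (4.2), and the form of $H_0'$.

By (5.2), $\delta\Lambda$ is $O(d)$ in $H^{1+\nu}$ and $\delta V$ is $O(d)$ in $H^\nu$. If $\tilde\Psi$ denotes the second solution, then
$$
(\partial_t-\Lambda\cdot\nabla)\delta\Psi=V\delta\Psi+\delta\Lambda\cdot\nabla\tilde\Psi+\delta V\,\tilde\Psi ,
$$
and the right side is $O(d)$ in $H^{-1/2}$ by (5.1).

A symmetric hyperbolic system with Lipschitz coefficients satisfies the energy estimate in $H^{-1/2}$, by duality and interpolation between $L^2$ and $H^1$. Also, (4.4) and (5.2) give $\|\partial_t\delta\gamma\|_2\lesssim d$. Hence
$$
d(t)\lesssim d(t_0)+\Bigl|\int_{t_0}^td(t')\,dt'\Bigr| .
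$$

If the data agree, then $d\equiv0$, so the metric, $\psi$ and $A$ agree. By (4.8), $|\partial_t\delta\theta|\le\sqrt2\,|\psi_t||\delta\theta|$. Gronwall's inequality, applied for almost every $x$, gives $\delta\theta=0$. Then $\mathring\psi$ agrees, and hence so do $\phi^1$ and $\phi^2$.

Finally, suppose that a sequence of $H^s$ data converges, with $s>\frac32$. The compactness argument above applies to the corresponding solutions, and uniqueness identifies every subsequential limit. This gives the asserted continuous dependence. ∎
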